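\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Isoperimetric inequalities and topological overlapping for affine buildings of every thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. We prove isoperimetric inequalities, in all degrees below $n$ and with arbitrary coefficients, for the finite quotients of every thick irreducible affine building of dimension $n\geq 2$. We show that these quotients have topological overlapping in their full dimension, with a constant that depends only on $n$. For Ramanujan complexes this confirms a suggestion of Gromov. We also show that strong enough local spectral expansion alone implies topological overlapping.

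\section{Introduction}

This article concerns the following property, introduced by Gromov in \cite{Gro}. We write $X^{(k)}$ for the set of $k$-simplices of a complex $X$.

\begin{definition}
A finite pure $n$-dimensional simplicial complex $X$ has $c$-topological overlapping if every continuous map $f:X\to\R^n$ admits a point $z\in\R^n$ with
$$|\{\sigma\in X^{(n)}: z\in f(\sigma)\}|\geq c\,|X^{(n)}|.$$
Complexes that have this property with a common $c>0$ form a family of topological expanders.
\end{definition}

Gromov suggested \cite[p.~422]{Gro} that the $2$-dimensional Ramanujan complexes over a fixed local field are topological expanders. He proved the required bound for maps that are boundedly many-to-one on faces. Kaufman, Kazhdan and Lubotzky \cite{KKL} left his question open, but proved overlapping for $2$-skeletons of $3$-dimensional Ramanujan complexes of large thickness. Oppenheim \cite{Opp15} extended this to the $2$-skeletons of quotients of affine buildings of any type, of dimension $n>2$ and of large thickness. Evra and Kaufman \cite{EK} reached the $(n-1)$-skeleton. Dikstein and Dinur \cite{DD} obtained constants that do not deteriorate as the thickness grows; see also \cite{KM}. Bounded degree coboundary expanders, which are in particular topological expanders, were constructed in \cite{CL,OAI}.

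All these results pass to a proper skeleton and need a large thickness or a large field. We remove both restrictions.

Throughout, an \emph{affine building} is thick, locally finite, irreducible and of dimension $n\geq 2$. As in \cite{Opp15}, a \emph{finite quotient} of an affine building $\wX$ is a complex $X=\wX/\Gamma$, where $\Gamma$ is a cocompact group of simplicial automorphisms whose nontrivial elements move every vertex a distance greater than $2$ in the $1$-skeleton.

Let $A$ be an abelian group. Denote by $C^k(X,A)$ the alternating $k$-cochains, with $C^{-1}(X,A)=0$, and by $d$ the differential. The norm $\|\phi\|$ of a $k$-cochain is the probability that $\phi$ is nonzero on a random $k$-face of a random $n$-simplex.

\begin{definition}
We say that $X$ satisfies the $(\nu,K)$-isoperimetric inequality over $A$ in degree $k$ if for every $\phi\in C^k(X,A)$ with $\|\phi\|\leq\nu$ there is $\psi\in C^{k-1}(X,A)$ such that
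$$\|\psi\|\leq K\|\phi\|,\qquad \|\phi-d\psi\|\leq K\|d\phi\|.$$
\end{definition}

In particular, a cochain of norm at most $\nu$ that is minimal in its class modulo coboundaries satisfies $\|d\phi\|\geq\|\phi\|/K$. This is the form of inequality proved in \cite{Opp15} for $A=\F_2$ and $k\leq2$.

\begin{theorem}\label{iso-building}
For every $n\geq2$ and $q\geq 2$ there are $\nu,K>0$ with the following property. Let $\wX$ be an $n$-dimensional affine building in which every panel lies in at most $q+1$ chambers. Then every finite quotient of $\wX$ satisfies the $(\nu,K)$-isoperimetric inequality in degrees $0,\dots,n-1$, over every abelian group.
\end{theorem}

Recall from \cite{Opp15,Opp18} that $X$ has \emph{$\lambda$-local spectral expansion} if its links of positive dimension, including $X$ itself, are connected, and its $1$-dimensional links have spectral gap at least $\lambda$. It was asked in \cite{Opp15} whether this condition alone, with $\lambda$ near $1$, gives isoperimetric inequalities. Over $\F_2$ it does not (remark \ref{F2-fails}). Over $\R$, with the same support norm, it does.

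\begin{theorem}\label{iso-spectral}
\begin{enumerate}
\item For every $n\geq1$ there are $\Lambda_n<1$ and $K$ such that every weighted $n$-dimensional complex with $\Lambda_n$-local spectral expansion satisfies the $(\frac12,K)$-isoperimetric inequality over $\R$ in degrees $0,\dots,n-1$.
\item For every $\lambda>\frac12$ there are $\nu,K>0$ such that every weighted $2$-dimensional complex with $\lambda$-local spectral expansion satisfies the $(\nu,K)$-isoperimetric inequality in degrees $0$ and $1$, over every abelian group.
\end{enumerate}
\end{theorem}

We show that these inequalities give overlapping with no loss of dimension. This leads to our main result.

\begin{theorem}\label{main}
For every $n\geq 2$ there is $c_n>0$ such that every finite quotient $X$ of every $n$-dimensional affine building has $c_n$-topological overlapping. The same holds for the $l$-skeleton of $X$, for every $1\leq l\leq n$.
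\end{theorem}

\begin{theorem}\label{main-spectral}
Every weighted $n$-dimensional complex with $\Lambda_n$-local spectral expansion has $c$-topological overlapping, where $c>0$ depends only on $n$. For $n=2$, any $\lambda>\frac12$ can replace $\Lambda_2$, with $c$ depending only on $\lambda$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item For every $n\geq2$, the Ramanujan complexes that are finite quotients of buildings of type $\widetilde A_n$ (see \cite{LSV}), over all local fields, form one family of topological expanders.
\item The $(n-1)$-skeletons of the finite quotients of any $n$-dimensional affine building are cosystolic expanders over every abelian group.
\end{enumerate}
\end{corollary}

\begin{remark}
A torus tiled by equilateral triangles is a quotient of a thin building, and its links have spectral gap exactly $\frac12$. Folding both circle factors maps it to the plane so that every point is covered by boundedly many triangles. So thickness is necessary in theorem \ref{main}, and the range $\lambda>\frac12$ in theorem \ref{main-spectral} is optimal. We do not determine the optimal $\Lambda_n$ for $n\geq3$. We also do not bound the top cofilling constant over $\F_2$; the proof avoids it.
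\end{remark}

\begin{remark}
The analogue of theorem \ref{main-spectral} for maps that are affine on simplices was studied in \cite{Opp20}. In the Riemannian setting, Bader and Sauer \cite{BS24} derived waist inequalities in codimension two from property (T). Fr\k{a}czyk and Lowe \cite{FL} used decay of matrix coefficients to reach codimensions up to a fixed fraction of the rank.

Our proof of theorem \ref{iso-building} plays such decay against the polynomial growth of flats. It uses the connectivity of the building at infinity, in the spirit of the vanishing theorems below the rank in \cite{BS25,BBBS}. It also uses random cones in spherical buildings, which go back to \cite{Gro,LMM}. The sources of the other ideas are given where they are used.
\end{remark}

\textbf{Structure of this article:} Section 2 collects the background. Section 3 derives overlapping from isoperimetric inequalities. Section 4 proves theorems \ref{iso-spectral} and \ref{main-spectral}. Section 5 proves theorem \ref{iso-building}, and section 6 proves theorem \ref{main} and corollary \ref{cor}.

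\section{Background definitions and results}

\subsection{Weighted simplicial complexes}

A \emph{weighted complex} is a finite pure $n$-dimensional complex $X$ with a probability measure $m$ of full support on $X^{(n)}$. If no measure is specified, it is uniform. Let $(v_0,\dots,v_n)$ be the vertices of an $m$-random $n$-simplex, in uniformly random order. For $\tau\in X^{(k)}$ put $m(\tau)=\Prob(\{v_0,\dots,v_k\}=\tau)$. Up to a normalization in each dimension, these are the weights of \cite{Opp15}. They make every skeleton a weighted complex.

We set $\|\phi\|=m(\supp\phi)$. Overlapping for a weighted complex is defined with $m$ in place of the uniform measure. For $U\subseteq X^{(k)}$, let $U^{\uparrow}$ be the set of $n$-simplices that contain a member of $U$. Then
\begin{equation}\label{up}
m(U)\leq m(U^\uparrow)\leq 2^{n+1}m(U).
\end{equation}

\subsection{Links and spectral gaps}

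The link $X_\tau$ carries the weight $m_\tau$ obtained by conditioning on $\tau$, and $X_\emptyset=X$. For a weighted complex $Z$ of positive dimension, let $\mathsf M$ be the operator of the random walk that moves from $v_0$ to $v_1$. Let $\gamma(Z)$ be its second largest eigenvalue, counted with multiplicity. The spectral gap is $1-\gamma(Z)$. Every function $g$ from $Z^{(0)}$ to a Hilbert space satisfies
\begin{equation}\label{poincare}
\tfrac12\E|g(v_0)-g(v_1)|^2\geq(1-\gamma(Z))\left(\E|g|^2-|\E g|^2\right).
\end{equation}
Suppose that $Z$ is a bipartite graph and $\gamma\geq0$. Then $\gamma(Z)\leq\gamma$ if and only if $\E\langle g,g'\rangle\leq\gamma\|g\|_2\|g'\|_2$ for all mean zero functions $g,g'$ on the two sides.

\begin{theorem}[\cite{Opp18}]\label{descent}
If an $n$-dimensional weighted complex $X$ has $(1-\gamma)$-local spectral expansion and $0\leq\gamma\leq\frac1{2n}$, then every link of positive dimension satisfies $\gamma(X_\tau)\leq\frac{\gamma}{1-(n-1)\gamma}\leq2\gamma$.
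\end{theorem}

\begin{theorem}[\cite{Gar,BSw}]\label{garland}
Let $Y$ be a weighted complex of dimension $k+1\geq1$. If $\gamma(Y_\tau)<\frac1{k+1}$ for every $\tau\in Y^{(k-1)}$, then the reduced cohomology $\widetilde H^k(Y,\R)$ vanishes.
\end{theorem}

\subsection{Affine buildings}

Our general reference is \cite{AB}. Let $\wX$ be an affine building with Coxeter system $(W,I)$, Coxeter matrix $(m_{st})$, word length $\ell$ and Weyl distance $\delta$. Each panel of type $s$ lies in $q_s+1\geq3$ chambers, where $q_s$ depends only on $s$ \cite{Par}. We scale the CAT(0) metric so that chambers have diameter $1$.

If $X=\wX/\Gamma$ is a finite quotient, then $\Gamma$ acts freely on simplices, and $\wX\to X$ is a covering that preserves the links of nonempty simplices. The type preserving subgroup $\Gamma_0\leq\Gamma$ has finite index. We use four standard facts.

\begin{enumerate}
\item[(B1)] A $1$-dimensional link of type $\{s,t\}$ is a generalized $m_{st}$-gon. For $m_{st}=2,3,4,6$, the square of its second eigenvalue is, respectively \cite{FH,Gar},
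$$0,\qquad\frac{q_s}{(q_s+1)^2},\qquad\frac{q_s+q_t}{(q_s+1)(q_t+1)},\qquad\frac{q_s+q_t+\sqrt{q_sq_t}}{(q_s+1)(q_t+1)}.$$
So the second eigenvalue is at most $\sqrt{3/(1+\min(q_s,q_t))}$. It is also at most $\gamma_{st}$, which we define to be $0,\ \sqrt2/3,\ 2/3,\ \sqrt{2/3}$ in the four cases. Note that $\gamma_{st}\leq\cos(\pi/m_{st})$, with strict inequality when $m_{st}\geq3$.

\item[(B2)] If $m_{st}\geq3$ then $q_t\leq q_s^3$, by the inequalities of Higman and of Haemers and Roos \cite[Section 1.7]{VM}. Since the diagram is connected, $\max q_s\leq(\min q_s)^{3^n}$.

\item[(B3)] The asymptote classes of geodesic rays form a spherical building $\partial\wX$ of dimension $n-1$. For every chamber of $\wX$ and every chamber of $\partial\wX$, some apartment contains the first and has the second in its boundary \cite[Chapter 11]{AB}.

\item[(B4)] If $n\geq3$, then $\wX$ is a Bruhat--Tits building, by Tits' classification \cite{Tits,Weiss}. Hence, in the group $G$ of type preserving automorphisms, the stabilizer $G_C$ of a chamber $C$ is transitive on $\{C':\delta(C,C')=w\}$ for every $w\in W$.
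\end{enumerate}

\section{Criteria for topological overlapping and for isoperimetry}

The criterion used in earlier works \cite{Gro,DKW} needs a filling bound for coboundaries of degree $n$. Deducing that bound from isoperimetric inequalities costs one dimension. We follow the same filling scheme, but we obtain the fillings of degree $n$ by moving in from infinity in small steps.

\begin{theorem}\label{criterion}
For $n\geq1$, $\nu>0$ and $K\geq1$ there is $c=c(n,\nu,K)>0$ such that the following holds. If a weighted $n$-dimensional complex $X$ satisfies the $(\nu,K)$-isoperimetric inequality over some field $A$ in degrees $0,\dots,n-1$, then $X$ has $c$-topological overlapping.
\end{theorem}

\begin{proof}
Put $K_n=K$, $K_k=K(1+2nK_{k+1})$ for $0\leq k<n$, and $c=\nu/K_0$. Suppose that $f:X\to\R^n$ is continuous and that $S_z=\{\sigma\in X^{(n)}:z\in f(\sigma)\}$ has weight less than $c$ for every $z$.

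Every $z$ has a neighbourhood that meets $f(\sigma)$ only for $\sigma\in S_z$. By the Lebesgue number lemma and \eqref{up}, there is $r>0$ with this property: for each $k$ and each set of diameter at most $r$, the $k$-simplices whose images meet the set have total weight less than $c$.

Let $Q$ be the cubical grid in $\R^n$ of mesh $r/(10\sqrt n)$. Subdivide $X$ until the image of each small simplex has diameter less than the mesh. Assign to each small simplex the smallest box of the grid that contains its image. These boxes form an acyclic carrier. So there is an augmentation preserving chain map, carried by the boxes, from the subdivision to $Q$. Composing with the subdivision operator and dualizing gives a cochain map
$$F:C^*(Q,A)\to C^*(X,A),\qquad F(1)=1.$$
We identify an oriented cube $e$ with its indicator cochain. The image of every simplex in $\supp F(e)$ comes within distance $r/5$ of $e$. Hence $\|F(e)\|<c$, and $F(e)=0$ for all but finitely many $e$.

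By descending induction on $k$ we construct, for each $k$-cube $e$, a cochain $h(e)\in C^{k-1}(X,A)$ such that
\begin{equation}\label{homotopy}
F(e)=dh(e)+h(de),\qquad\|h(e)\|\leq K_kc,
\end{equation}
and $h(e)=0$ for all but finitely many $e$. Here $h$ is extended linearly.

Let $k=n$. We claim that for each $n$-cube $e$ there is $h(e)$ with $dh(e)=F(e)$ and $\|h(e)\|\leq K\|F(e)\|$. This is clear for cubes far from $f(X)$. Suppose that it holds for $e$, and that $e'$ shares a facet $a$ with $e$. Orient the cubes so that $da=e'-e$. Then $\phi=h(e)+F(a)$ satisfies
$$d\phi=F(e'),\qquad\|\phi\|\leq(K+1)c\leq\nu.$$
The inequality in degree $n-1$ gives $\psi$ with $\|\phi-d\psi\|\leq K\|F(e')\|$, and we take $h(e')=\phi-d\psi$. Any two $n$-cubes are joined by a chain of adjacent ones, so the claim follows.

Let $k<n$, and put $\eta=F(e)-h(de)$. By \eqref{homotopy} in degree $k+1$, $\eta$ is a cocycle. Since $e$ is a facet of at most $2n$ cubes, $\|\eta\|\leq(1+2nK_{k+1})c\leq\nu$. The inequality in degree $k$ gives $h(e)$ with $dh(e)=\eta$ and $\|h(e)\|\leq K\|\eta\|$. This completes the induction.

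For a vertex $e$ we have $h(e)=0$, so $F(e)=h(de)$. Let $u$ be the sum of the vertices in a very large box centred at the origin. Then $F(u)=1$, while $du$ is supported on distant edges, on which $h$ vanishes. Thus $1=h(du)=0$, a contradiction.
\end{proof}

To prove an isoperimetric inequality it is enough to halve the norm.

\begin{lemma}\label{halving}
Suppose that for every $\phi\in C^k(X,A)$ with $\|\phi\|\leq\nu$ there is $\psi\in C^{k-1}(X,A)$ with
$$\|\psi\|\leq K\|\phi\|,\qquad\|\phi-d\psi\|\leq\tfrac12\|\phi\|+K\|d\phi\|.$$
Then $X$ satisfies the $(\nu,4K)$-isoperimetric inequality over $A$ in degree $k$.
\end{lemma}

\begin{proof}
Put $\phi_0=\phi$. While $\|\phi_i\|>4K\|d\phi\|$, apply the hypothesis to $\phi_i$ and put $\phi_{i+1}=\phi_i-d\psi_i$. Then $d\phi_{i+1}=d\phi$ and $\|\phi_{i+1}\|\leq\frac34\|\phi_i\|$. The process stops because the norm takes finitely many values. The sum $\psi=\sum\psi_i$ has norm at most $4K\|\phi\|$.
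\end{proof}

\section{Isoperimetric inequalities from spectral gaps}

\subsection{Real coefficients}

We show that a small set of simplices can be removed from a good local spectral expander, together with a few more, so that theorem \ref{garland} applies to what is left. For graphs this idea appears in \cite{AC}. Our hierarchy of thresholds is related to the fat faces of \cite{EK}.

\begin{lemma}\label{sampling}
Let $Z$ be a weighted complex of dimension at least $r\geq1$, all of whose links of positive dimension have second eigenvalue at most $\gamma\geq0$. Let $B\subseteq Z^{(0)}$, $U\subseteq Z^{(r-1)}$ and $\theta\geq\max(\gamma,m(B))$. For a random ordered $r$-simplex $(w,v_1,\dots,v_r)$,
$$\Prob\left(w\in B,\ \{v_1,\dots,v_r\}\in U\right)\leq6^r\theta\,m(U)+2r\gamma\,m(B).$$
\end{lemma}

\begin{proof}
Let $V=\{v:\Prob(w\in B\mid v_1=v)>6\theta\}$. Put $b=m(B)$, $u=m(V)$ and $e=\Prob(w\in B,v_1\in V)$. We first show that $e\leq2\gamma b$. We may assume $b,u>0$. For $g=1_B/b+1_V/u$,
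$$\frac{2e}{bu}\leq\langle\mathsf Mg,g\rangle\leq\gamma\|g\|_2^2+(\E g)^2\leq2\gamma\left(\frac1b+\frac1u\right)+4.$$
Hence $e\leq\gamma b+(\gamma+2b)u\leq\gamma b+3\theta u\leq\gamma b+e/2$, as claimed.

Now put $g_i=\Prob(w\in B\mid v_1,\dots,v_i)$. Apply the claim in the link of $\{v_1,\dots,v_{i-1}\}$, with $6^{i-1}\theta$ in place of $\theta$, and average. This gives
$$\Prob\left(w\in B,\ g_{i-1}\leq6^{i-1}\theta,\ g_i>6^i\theta\right)\leq2\gamma\,\E g_{i-1}=2\gamma b.$$
Since $g_0\leq\theta$, summing over $i$ gives $\Prob(w\in B,\ g_r>6^r\theta)\leq2r\gamma b$. The event $g_r\leq6^r\theta$ contributes at most $6^r\theta\,m(U)$ to the probability in the lemma.
\end{proof}

\begin{proposition}\label{pruning}
For every $n\geq1$ there are $\gamma>0$ and $N$ with the following property. Let $X$ be a weighted $n$-dimensional complex whose links of positive dimension have second eigenvalue at most $\gamma$. Let $S\subseteq X^{(n)}$ with $m(S)\leq1/N$. Then $X$ has a pure $n$-dimensional subcomplex $Y$, containing no member of $S$, such that for $0\leq k\leq n-1$,
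$$\widetilde H^k(Y,\R)=0,\qquad m(X^{(k)}\setminus Y^{(k)})\leq N\,m(S).$$
\end{proposition}

\begin{proof}
Put $\varepsilon_{n-1}=\varepsilon=\frac1{4n}$, and $\varepsilon_{k-1}=\varepsilon_k/(2\cdot7^n)$ for $0\leq k\leq n-1$. Put
$$N_0=\prod_{k=0}^{n-1}\frac2{\varepsilon_k},\qquad\gamma=\min\left\{\varepsilon_{-1},\frac1{2^{n+2}n^2N_0}\right\},\qquad N=\frac{2^{n+2}N_0}{\varepsilon_{-1}}.$$

We mark simplices, beginning with all the members of $S$. A simplex is \emph{dead} if it contains a marked simplex, and \emph{alive} otherwise. An alive $k$-simplex $\tau$, where $-1\leq k\leq n-1$, is \emph{weak} if
$$m_\tau\left(\{w:\tau\cup\{w\}\text{ is dead}\}\right)>\varepsilon_k.$$
As long as some simplex is weak and $\emptyset$ is not weak, mark a weak simplex of the smallest possible dimension. Let $p_k$ be the weight of the marked $k$-simplices at the end, and let $p=\max_kp_k$. Thus $p_n=m(S)$.

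\textbf{Step 1: few simplices are marked.} Fix $0\leq k\leq n-1$, and let $\tau=\{v_0,\dots,v_k\}$ and $w=v_{k+1}$ be random. A simplex is alive and weak just before it is marked. So with probability at least $\varepsilon_kp_k$, the simplex $\tau$ is marked and $\rho\cup\{w\}$ was marked earlier for some $\rho\subseteq\tau$. The case $\rho=\tau$ has probability at most $p_{k+1}$.

Consider $\rho=\{v_0,\dots,v_{j-1}\}$, where $0\leq j\leq k$, and condition on $\rho$. We may assume that some marked $k$-simplex contains $\rho$. Let $B_\rho$ be the set of $w$ for which $\rho\cup\{w\}$ was marked before the last such $k$-simplex. At that step $\rho$ was alive, and it was not weak because its dimension is less than $k$. Hence $m_\rho(B_\rho)\leq\varepsilon_{k-1}$.

Apply lemma \ref{sampling} in $X_\rho$ with $\theta=\varepsilon_{k-1}$, $r=k+1-j$, $B=B_\rho$, and $U$ the set of simplices whose union with $\rho$ is a marked $k$-simplex. After averaging over $\rho$, this case has probability at most $6^{k+1-j}\varepsilon_{k-1}p_k+2n\gamma p_j$. By symmetry, the same bound holds for each of the $\binom{k+1}j$ subsets of $\tau$ of size $j$. Therefore
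$$\varepsilon_kp_k\leq p_{k+1}+7^n\varepsilon_{k-1}p_k+2^{n+1}n\gamma p,$$
that is, $p_k\leq\frac2{\varepsilon_k}(p_{k+1}+2^{n+1}n\gamma p)$. Iterating gives $p\leq N_0(m(S)+2^{n+1}n^2\gamma p)$, and so $p\leq2N_0m(S)$.

It follows that the dead simplices of each dimension have weight at most $2^{n+1}p\leq N m(S)$. Also $p_0\leq\varepsilon_{-1}$, so $\emptyset$ is not weak at the end. Hence no simplex is weak at the end.

\textbf{Step 2: the cohomology vanishes.} Let $Y$ consist of the alive simplices. Since none of them is weak, $Y$ is pure of dimension $n$. Fix $k\leq n-1$, and weight the $(k+1)$-skeleton of $Y$ by the normalized restriction of $m$ to $Y^{(k+1)}$. In this skeleton, the link of $\tau\in Y^{(k-1)}$ is a subgraph of the $1$-skeleton of $X_\tau$. Each of its vertices keeps at least a $1-\varepsilon$ fraction of its weighted degree.

Let $g$ be a function on the vertices of the subgraph, extended by zero, with mean zero in $X_\tau$. On the deleted edges use $|g(u)g(v)|\leq\frac12(g(u)^2+g(v)^2)$. This shows that the adjacency form of the subgraph, evaluated at $g$, is at most
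$$\langle\mathsf Mg,g\rangle+\varepsilon\|g\|_2^2\leq(\gamma+\varepsilon)\|g\|_2^2.$$
Here the edge weights and the norm are those of $X_\tau$. The squared norm of $g$ with respect to the degrees in the subgraph is at least $(1-\varepsilon)\|g\|_2^2$. By the min-max principle, the second eigenvalue of the subgraph is at most
$$\frac{\gamma+\varepsilon}{1-\varepsilon}\leq\frac2{4n-1}<\frac1{k+1}.$$
Theorem \ref{garland} gives $\widetilde H^k(Y,\R)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{iso-spectral}(1)]
Take $\Lambda_n=1-\gamma/2$, with $\gamma$ from proposition \ref{pruning}. By theorem \ref{descent}, that proposition applies to $X$. Put $N'=2^{n+1}N$. We claim that for every $\phi\in C^k(X,\R)$ with $k\leq n-1$ there is a coboundary $\beta$, a constant if $k=0$, such that
\begin{equation}\label{cobexp}
\|\phi-\beta\|\leq N'\|d\phi\|.
\end{equation}
Let $S=(\supp d\phi)^\uparrow$. If $m(S)>1/N$, take $\beta=0$. Otherwise $\phi$ is a cocycle on the pure complex $Y$ given by the proposition. So $\phi$ agrees on $Y$ with a coboundary of $X$, and \eqref{cobexp} follows from \eqref{up}.

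Now let $\|\phi\|\leq\frac12$, and choose $\beta$ closest to $\phi$. If $k=0$ we may take $\beta=0$, and we are done. If $k\geq1$, then $\|\beta\|\leq2\|\phi\|$. Applying \eqref{cobexp} to a primitive of $\beta$ gives a primitive $\psi$ with $\|\psi\|\leq N'\|\beta\|\leq2N'\|\phi\|$.
\end{proof}

\begin{remark}\label{F2-fails}
The same statement is false over $\F_2$ in degree $2$. Following \cite{GW}, take a random $\F_2$-valued $1$-cochain $\alpha$ on the complete complex with $r$ vertices. Let $Z$ consist of the triangles on which $d\alpha=0$, with their faces. The vertex links of $Z$ are random graphs of density $\frac12$. So with high probability their spectral gaps are $1-o(1)$, and $\alpha$ is a nontrivial cocycle on $Z$.

The join $X$ of $Z$ with $r$ points is $3$-dimensional and has $(1-o(1))$-local spectral expansion. Fix one of these points $v$. Put $\phi(\{v\}\cup e)=\alpha(e)$ for edges $e$ of $Z$, and $\phi=0$ elsewhere. Then $\phi$ is a cocycle of norm at most $1/r$. It is not a coboundary, since on a suspension of $Z$ it restricts to the suspension of $\alpha$.
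\end{remark}

\subsection{Dimension two}

Let $X$ be a connected weighted $2$-dimensional complex and let $\phi\in C^1(X,A)$. We apply \.Zuk's argument \cite{Zuk,BSw} to the near covering of $X$ defined by $\phi$ (compare \cite{DM}).

Write $|\cdot|$ for the norm of $\ell^2(A)$, and let $(\pi_a\xi)(b)=\xi(a+b)$. For $f:X^{(0)}\to\ell^2(A)$ and a random ordered edge $(v,u)$, put
$$D_v(u)=\pi_{\phi(v,u)}f(u)-f(v),\qquad Lf(v)=-\E[D_v(u)\mid v],$$
$$\cE(f)=\langle Lf,f\rangle=\tfrac12\E|D_v(u)|^2.$$
The operator $L$ is self-adjoint and nonnegative. We consider the following inequality, for all $A$, all $\phi$, and all $f$ with $|f(v)|\leq1$ for every $v$:
\begin{equation}\label{bochner}
\cE(f)\leq K_0\left(\|Lf\|_2^2+\|d\phi\|\right).
\end{equation}
The angle condition in the next lemma is a known criterion for property (T); see \cite{Kas,Opp24}.

\begin{lemma}\label{bochner-lemma}
Inequality \eqref{bochner} holds in each of the following cases, with $K_0$ depending only on $\gamma$, respectively on $\gamma_0,\gamma_1,\gamma_2$.
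\begin{enumerate}
\item $\gamma(X_v)\leq\gamma<\frac12$ for every vertex $v$.
\item A finite cover of $X$ is $3$-partite, the links of its vertices of type $i$ have second eigenvalue at most $\gamma_i\in[0,1)$, and $\sum_i\arccos\gamma_i>\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a triangle $(v,u,w)$ we always have $|D_v(u)-D_v(w)|\leq2$. If $d\phi$ vanishes on the triangle, then $|D_v(u)-D_v(w)|=|D_u(w)|$. Thus, for a random triangle,
\begin{equation}\label{flat}
\E|D_v(u)-D_v(w)|^2\leq\E|D_u(w)|^2+4\|d\phi\|.
\end{equation}
In case 1, apply \eqref{poincare} to $D_v$ in each link $X_v$ and average. This gives
$$\cE(f)+2\|d\phi\|\geq(1-\gamma)\left(2\cE(f)-\|Lf\|_2^2\right),$$
which implies \eqref{bochner}.

In case 2 we pull $\phi$ and $f$ back to the cover, so we may assume that $X$ is $3$-partite. Order the random triangle $(u_0,u_1,u_2)$ by type. For $\{i,j,k\}=\{0,1,2\}$, put $x_i=(\E|D_{u_j}(u_k)|^2)^{1/2}$. Then $6\cE(f)=x_0^2+x_1^2+x_2^2$.

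Let $\mu_j,\mu_k$ be the means of $D_{u_i}$ on the two sides of the link of $u_i$. Then $\langle\mu_j,\mu_k\rangle\leq|\frac12(\mu_j+\mu_k)|^2=|Lf(u_i)|^2$. The bipartite spectral bound and the Cauchy--Schwarz inequality give
$$\E\langle D_{u_i}(u_j),D_{u_i}(u_k)\rangle\leq3\|Lf\|_2^2+\gamma_ix_jx_k.$$
Inequality \eqref{flat} also holds for this ordering, so
$$x_j^2+x_k^2-2\gamma_ix_jx_k-x_i^2\leq6\|Lf\|_2^2+4\|d\phi\|\qquad(i=0,1,2).$$
The three left hand sides cannot all be nonpositive at a nonzero point of $[0,\infty)^3$. If they were, the $x_i$ would be positive and would be the sides of a Euclidean triangle with angles at least $\arccos\gamma_i$. By compactness and homogeneity, the largest of the three is at least a positive constant times $\sum x_i^2$.
\end{proof}

\begin{proposition}\label{heat}
If \eqref{bochner} holds, then $X$ satisfies the $(\nu,K)$-isoperimetric inequality in degrees $0$ and $1$ over every abelian group, where $\nu,K$ depend only on $K_0$.
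\end{proposition}

\begin{proof}
Take $A=0$ and apply \eqref{bochner} to eigenfunctions. Since $X$ is connected, its spectral gap is at least $1/K_0$. Applying \eqref{poincare} to the indicator of the support, we get $\|d\phi\|\geq\|\phi\|/K_0$ for every $0$-cochain, over any group, with $\|\phi\|\leq\frac12$.

Let $\phi\in C^1(X,A)$. Let $f_0$ be the constant function whose value is the indicator of $0\in A$, and put $f_t=e^{-tL}f_0$. Then $\cE(f_0)=\|\phi\|$, and each $f_t(v)$ is a probability vector on $A$. By \eqref{bochner},
$$\frac{d}{dt}\cE(f_t)=-2\|Lf_t\|_2^2\leq-\frac2{K_0}\cE(f_t)+2\|d\phi\|.$$
Hence $\cE(f_t)\leq e^{-2t/K_0}\|\phi\|+K_0\|d\phi\|$. The spectral theorem also gives $\|f_t-f_0\|_2^2\leq t\|\phi\|$. Fix $t$ with $(50K_0+4)e^{-2t/K_0}\leq\frac12$, and suppose that $\|\phi\|\leq1/(400t)$.

Let $g(v)$ be the largest coordinate of $f_t(v)$. Then $\E g\geq1-\|f_t-f_0\|_2\geq0.95$. Also $|g(u)-g(v)|\leq|D_v(u)|$, where $D$ now refers to $f_t$. By \eqref{poincare}, the variance of $g$ is at most $K_0\cE(f_t)$. So $\Prob(g<\frac34)\leq25K_0\cE(f_t)$.

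If $g(v)\geq\frac34$, let $\psi(v)\in A$ be the position of the largest coordinate. Otherwise let $\psi(v)=0$. If $\psi(v)\neq0$ then $|f_t(v)-f_0(v)|^2\geq\frac12$, so $\|\psi\|\leq2t\|\phi\|$. If $g(u),g(v)\geq\frac34$ and $\phi(v,u)\neq\psi(u)-\psi(v)$, then $|D_v(u)|^2\geq\frac12$. Therefore
$$\|\phi-d\psi\|\leq(50K_0+4)\cE(f_t)\leq\tfrac12\|\phi\|+(50K_0+4)K_0\|d\phi\|.$$
Lemma \ref{halving} finishes the proof.
\end{proof}

Case 1 of lemma \ref{bochner-lemma} and proposition \ref{heat} prove theorem \ref{iso-spectral}(2). Theorem \ref{main-spectral} now follows from theorems \ref{iso-spectral} and \ref{criterion}.

\section{Isoperimetric inequalities for affine buildings}

We now prove theorem \ref{iso-building}. For $n=2$ the three angles $\pi/m_{st}$ sum to $\pi$. By (B1), case 2 of lemma \ref{bochner-lemma} applies, with the cover $\wX/\Gamma_0$, and proposition \ref{heat} gives the theorem. This includes the exotic buildings. For the rest of the section we assume $n\geq3$.

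The plan is to push each simplex of dimension less than $n$ a long distance $R$ along geodesic rays. The pushed simplex meets only polynomially many chambers, while the spheres of radius $R$ equidistribute in $X$ exponentially fast. So almost every simplex can be pushed off the support of a given small cochain.

\subsection{Equidistribution of spheres}

We regard functions on the chambers of $X_0=\wX/\Gamma_0$ as $\Gamma_0$-invariant functions on the chambers of $\wX$. Norms and means refer to the uniform probability measure on $X_0^{(n)}$. For $w\in W$, let $T_wf(C)$ be the average of $f$ over $\{C':\delta(C,C')=w\}$. The first half of the next proof is the cosine matrix argument of \cite{Kas,GO}.

\begin{lemma}\label{mixing}
There are $\theta<1$ and $K_1$, depending only on $n$, such that $\|T_wf\|_2\leq K_1\theta^{\ell(w)}\|f\|_2$ for every $w\in W$ and every $f$ of mean zero.
\end{lemma}

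\begin{proof}
There are finitely many types in each dimension, so the constants may depend on $(W,I)$. Let $P_s$ be the orthogonal projection that averages over the chambers containing each panel of type $s$, and put $Q_s=1-P_s$.

By (B1), $\|P_s+P_t\|\leq1+\gamma_{st}$ on the functions of mean zero on an $\{s,t\}$-residue. So the nonzero eigenvalues of $Q_s+Q_t$ are at least $1-\gamma_{st}$. This means that
$$Q_sQ_t+Q_tQ_s\geq-\gamma_{st}(Q_s+Q_t).$$
Since $W$ is irreducible and affine, there are $a_s>0$ with $\sum a_s=1$ and $a_s=\sum_{t\neq s}\cos(\pi/m_{st})a_t$. The operator $\Delta=\sum a_sQ_s$ satisfies
$$\Delta^2\geq\sum_sa_s\Big(a_s-\sum_{t\neq s}\gamma_{st}a_t\Big)Q_s\geq\kappa\Delta.$$
Here $\kappa>0$ depends only on $(W,I)$, because each $s$ has some $t$ with $m_{st}\geq3$. The kernel of $\Delta$ consists of the constants. So every $f$ of mean zero satisfies
\begin{equation}\label{gap}
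\max_s\|Q_sf\|_2^2\geq\kappa\|f\|_2^2.
\end{equation}

The operator $T_w$ is the product of the $T_s$ along a reduced word for $w$, and $T_s=1-(1+q_s^{-1})Q_s$. Since $q_s\geq2$,
$$\|f\|_2^2-\|T_sf\|_2^2\geq\tfrac34\|Q_sf\|_2^2,\qquad\|T_sf-f\|_2\leq\tfrac32\|Q_sf\|_2.$$
The proper standard parabolic subgroups of $W$ are finite. So there is $r$ such that every reduced word of length $r$ contains every generator. Let $s_1,\dots,s_r$ be such a word. Put $f_0=f$, $f_i=T_{s_i}f_{i-1}$ and $\eta=\|f_0\|_2^2-\|f_r\|_2^2$. For each $j$,
$$\|Q_{s_j}f\|_2\leq\|Q_{s_j}f_{j-1}\|_2+\|f_{j-1}-f\|_2\leq\tfrac32\sum_{i=1}^r\|Q_{s_i}f_{i-1}\|_2\leq\sqrt{3r\eta}.$$
By \eqref{gap}, $\|f_r\|_2^2\leq(1-\frac\kappa{3r})\|f\|_2^2$. Now cut a reduced word for $w$ into blocks of length $r$.
\end{proof}

\subsection{Random directions at infinity}

Fix $0\leq k\leq n-1$. From now on $K_2,K_3,\dots$ depend only on $n$ and $q$. Let $D=D(n,q)$ bound the number of simplices that meet a given simplex, in $\wX$ and in $X$.

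Choose a representative $\tau$ of each $\Gamma$-orbit of nonempty simplices of dimension at most $k$. Its stabilizer $G_\tau$ in $G$ is compact. Let $\zeta_\tau$ be the image of a fixed chamber of $\partial\wX$ under a Haar random element of $G_\tau$, independently for the different orbits. Extend the definition by $\zeta_{g\tau}=g\zeta_\tau$ for $g\in\Gamma$.

Since $\Gamma$ normalizes $G$, the law of every $\zeta_\tau$ is $G_\tau$-invariant. The faces of a simplex $\sigma$ lie in different orbits. Hence
\begin{equation}\label{invariance}
\text{the joint law of }(\zeta_\tau)_{\tau\subseteq\sigma}\text{ is }G_C\text{-invariant for every chamber }C\supseteq\sigma.
\end{equation}

Define subcomplexes $Z_\sigma\subseteq\partial\wX$ by induction on $\dim\sigma\leq k$. The complex $Z_\sigma$ is the union of $\zeta_\sigma$ and of all minimal galleries from $\zeta_\sigma$ to chambers of $Z_\tau$, for nonempty $\tau\subsetneq\sigma$. Thus $Z_\tau\subseteq Z_\sigma$ for $\tau\subseteq\sigma$, and $Z_{g\sigma}=gZ_\sigma$ for $g\in\Gamma$.

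\begin{lemma}\label{connected}
The complex $Z_\sigma$ is $(n-2)$-connected, and its number of chambers is bounded in terms of $n$.
\end{lemma}

\begin{proof}
All minimal galleries between two chambers lie in one apartment, so the bound follows by induction.

For the connectivity we use the proof of the Solomon--Tits theorem. Note that $Z_\sigma$ contains every minimal gallery from $\zeta_\sigma$ to any of its chambers. Order its chambers by nondecreasing distance from $\zeta_\sigma$. Suppose that a face $\rho$ of a chamber $\zeta$ lies in an earlier chamber. Then $\zeta$ is not the projection of $\zeta_\sigma$ to $\rho$. Some minimal gallery from $\zeta_\sigma$ to $\zeta$ passes through that projection, and its penultimate chamber is an earlier chamber of $Z_\sigma$ that contains $\rho$. So the ordering is a shelling. A shellable pure complex of dimension $n-1$ is $(n-2)$-connected.
\end{proof}

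For $x\in\wX$ and $\xi\in\partial\wX$, let $E_t(x,\xi)$ be the point at distance $t$ from $x$ on the ray from $x$ to $\xi$. For $R\geq2$ and a $k$-simplex $\sigma$, let $U_\sigma$ be the set of chambers of $\wX$ that meet $E_R(\sigma\times Z_\sigma)$.

The events $\{C'\in U_\sigma\}$ are measurable. Indeed, the chambers at infinity form a compact metrizable space in which being equal or adjacent is a closed relation, so these events are countable unions of compact sets.

\begin{proposition}\label{avoid}
There are $R$ and $\nu_0>0$, depending only on $n$ and $q$, with the following property. Let $S\subseteq X^{(n)}$ satisfy $m(S)\leq\nu_0$. Then the chambers $\zeta_\tau$ can be chosen so that the set of $\sigma\in X^{(k)}$ for which the image of $U_\sigma$ in $X$ meets $S$ has weight at most $2^{-n-2}m(S)$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a $k$-simplex of $\wX$ and let $C\supseteq\sigma$ be a chamber. For each chamber $\zeta$ of $Z_\sigma$, (B3) shows that $E_R(\sigma\times\zeta)$ lies in a ball of radius $R+1$ in an apartment. By lemma \ref{connected},
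$$|U_\sigma|\leq K_2R^n.$$
Each $C'\in U_\sigma$ contains a point at distance exactly $R$ from a point of $C$. So $\delta(C,C')$ belongs to
$$W_R=\{w\in W:R-1\leq\ell(w)\leq K_3R\},$$
and $|W_R|\leq K_4R^n$.

By \eqref{invariance} and (B4), $\Prob(C'\in U_\sigma)$ depends only on $w=\delta(C,C')$. It is therefore at most $K_2R^n$ divided by the number of chambers at Weyl distance $w$ from $C$. Let $B_\sigma$ be the event that the image of $U_\sigma$ meets $S$. It depends only on the orbit of $\sigma$. Summing over $C'$ gives
$$\Prob(B_\sigma)\leq\Phi(C),\qquad\text{where }\Phi=K_2R^n\sum_{w\in W_R}T_w1_S.$$
By lemma \ref{mixing},
$$\E\Phi\leq K_5R^{2n}m(S),\qquad\|\Phi-\E\Phi\|_2\leq K_5R^{2n}\theta^R\,m(S)^{1/2}.$$
Choose $R$ so that $(8DK_5R^{2n}\theta^R)^2\leq2^{-n-2}$. Then choose $\nu_0$ so that $K_5R^{2n}\nu_0\leq\frac1{8D}$. By Chebyshev's inequality, the chambers of $X_0$ with $\Phi>\frac1{4D}$ have measure at most $2^{-n-2}m(S)$.

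Call $\sigma\in X^{(k)}$ \emph{bad} if $\Prob(B_\sigma)>\frac1{4D}$. Every chamber of $X_0$ whose image contains a bad simplex has $\Phi>\frac1{4D}$. By \eqref{up}, the bad simplices have weight at most $2^{-n-2}m(S)$.

The event $B_\sigma$ is determined by the variables attached to the faces of $\sigma$. So it is independent of the family of all $B_{\sigma'}$ with $\sigma'$ disjoint from $\sigma$ in $X$, and this family omits at most $D$ events. The Lov\'asz local lemma \cite{EL} states that finitely many events of probability at most $\frac1{4D}$, each independent of all but $D$ of the others, can be avoided simultaneously. Apply it to the events $B_\sigma$ with $\sigma$ not bad.
\end{proof}

\subsection{Proof of theorem \ref{iso-building}}

Let $\phi\in C^k(X,A)$ with $\|\phi\|\leq2^{-n-1}\nu_0$, and put $S=(\supp\phi)^\uparrow$. By \eqref{up}, $m(S)\leq2^{n+1}\|\phi\|\leq\nu_0$. Fix the chambers $\zeta_\tau$ as in proposition \ref{avoid}.

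There is a $\Gamma$-equivariant map $\xi$ from the $k$-skeleton of $\wX$ to $\partial\wX$ that sends each simplex $\sigma$ continuously into $Z_\sigma$. We build it by induction on dimension, one orbit at a time. The boundary of $\sigma$ is a sphere of dimension at most $k-1\leq n-2$ and is already mapped into $Z_\sigma$. So the map extends over $\sigma$ by lemma \ref{connected}.

The maps $x\mapsto E_{tR}(x,\xi(x))$, for $0\leq t\leq1$, form a $\Gamma$-equivariant homotopy. It is continuous by (B3), since inside an apartment the rays are straight lines. It descends to a homotopy
$$p:[0,1]\times X_k\to X,$$
where $X_k$ is the $k$-skeleton of $X$ and $p(0,\cdot)$ is the inclusion.

Triangulate $[0,1]\times X_k$ by subdividing the cells $[0,1]\times\sigma$, so finely that $p$ has a simplicial approximation $u$. Thus $u(y)$ always lies in the smallest simplex that contains $p(y)$. For an oriented simplex $\sigma$ of $X_k$, define integral chains
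$$P\sigma=u_*(\{1\}\times\sigma),\qquad H\sigma=u_*([0,1]\times\sigma).$$
On $\{0\}\times X_k$ the map $u$ is a simplicial approximation of the inclusion, so $u_*(\{0\}\times\sigma)=\sigma$. Hence $\partial H+H\partial=P-1$. The $(k-1)$-cochain $\psi=-\phi\circ H$ therefore satisfies
\begin{equation}\label{identity}
\phi-d\psi=\phi\circ P-(d\phi)\circ H.
\end{equation}

Suppose that $\phi(P\sigma)\neq0$. Then the smallest simplex containing some point of $p(\{1\}\times\sigma)$ has a face in $\supp\phi$. Any chamber containing that point belongs both to $S$ and to the image of $U_\sigma$. By proposition \ref{avoid},
$$\|\phi\circ P\|\leq2^{-n-2}m(S)\leq\tfrac12\|\phi\|.$$

The chain $H\sigma$ is supported within distance $R+1$ of $\sigma$. The number of simplices within that distance of a given simplex is bounded in terms of $n$ and $q$. So is the ratio between the weights of any two nonempty simplices. Hence
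$$\|\psi\|\leq K_6\|\phi\|,\qquad\|(d\phi)\circ H\|\leq K_6\|d\phi\|.$$
By \eqref{identity}, $\|\phi-d\psi\|\leq\frac12\|\phi\|+K_6\|d\phi\|$. Lemma \ref{halving} completes the proof. \qed

\section{Topological overlapping for quotients of affine buildings}

For a fixed building, theorems \ref{iso-building} and \ref{criterion} already give overlapping. To make the constant independent of the building, we use theorem \ref{main-spectral} when the thickness is large.

\begin{proof}[Proof of theorem \ref{main}]
Overlapping passes from a finite cover to its base, so we may assume that $\Gamma$ preserves types. Fix $1\leq l\leq n$. Choose $q_0=q_0(n)$ so large that $\gamma=2\sqrt{3/(q_0+1)}$ satisfies
$$n\gamma\leq1-\max_{1\leq j\leq n}\Lambda_j<1.$$

\textbf{Case 1: $\min q_s\geq q_0$.} All links of $X$ of positive dimension are connected. By (B1) and theorem \ref{descent}, they have second eigenvalue at most $\gamma$.

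Consider such a link $X_\tau$, with $r\leq n+1$ types of vertices. Let $g_i,g_j$ be functions of mean zero and norm one on its vertices of two different types $i,j$. Extend them by zero and put $g=g_i+g_j$. Then
$$\|g\|_2^2=\frac2r,\qquad\langle\mathsf Mg,g\rangle=\frac{2\,\E[g_ig_j]}{r(r-1)},$$
where the expectation is over a random edge of type $\{i,j\}$. So $\E[g_ig_j]\leq n\gamma$. That is, the bipartite graph spanned by any two types in $X_\tau$ has spectral gap at least $1-n\gamma$, and in particular it is connected.

Choose a set $J$ of $l+1$ types that maximizes the number of $l$-simplices of type $J$. Let $X_J$ be the subcomplex spanned by the vertices with types in $J$. All simplices of type $J$ lie in the same number of chambers, so the uniform measure on $X^{(n)}$ induces the uniform measure on $X_J^{(l)}$. By the previous paragraph, $X_J$ has $\Lambda_l$-local spectral expansion. By theorem \ref{main-spectral}, it has overlapping with a constant depending only on $l$. Since $X_J$ contains at least a $2^{-n-1}$ fraction of $X^{(l)}$, the result follows.

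\textbf{Case 2: $\min q_s<q_0$.} By (B2), every $q_s$ is at most $q=q_0^{3^n}$, which depends only on $n$. By theorem \ref{iso-building}, the $l$-skeleton of $X$ with the weight $m$ satisfies the $(\nu,K)$-isoperimetric inequality over $\F_2$ in degrees $0,\dots,l-1$, with $\nu,K$ depending only on $n$. Theorem \ref{criterion} gives overlapping with respect to $m$. On $X^{(l)}$, the weight $m$ and the uniform measure agree up to a factor bounded in terms of $n$ and $q$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
The first assertion is a special case of theorem \ref{main}. For the second, take $\nu,K$ from theorem \ref{iso-building}. Every cocycle of degree at most $n-1$ that is not a coboundary has norm greater than $\nu$.

Let $\phi\in C^k(X,A)$ with $k\leq n-2$. If $\|d\phi\|\leq\nu$, the inequality in degree $k+1$ gives $\psi$ with $d\psi=d\phi$ and $\|\psi\|\leq K\|d\phi\|$. Otherwise $\|\phi\|\leq1\leq\|d\phi\|/\nu$. In both cases $\phi$ lies within distance $\max(K,1/\nu)\|d\phi\|$ of a cocycle. These two properties are the definition of cosystolic expansion.
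\end{proof}

\begin{thebibliography}{BBBS}

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[AC]{AC} N. Alon and F. R. K. Chung, Explicit construction of linear sized tolerant networks, \emph{Discrete Math.} 72 (1988).

\bibitem[BBBS]{BBBS} S. Bader, S. Bader, U. Bader and R. Sauer, Fixed point properties and cohomology of Banach representations of arithmetic groups, arXiv:2609.24951.

\bibitem[BS24]{BS24} U. Bader and R. Sauer, Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group, arXiv:2407.19783.

\bibitem[BS25]{BS25} U. Bader and R. Sauer, Higher property T and below-rank phenomena of lattices, arXiv:2511.20192.

\bibitem[B\'S]{BSw} W. Ballmann and J. \'Swi\k{a}tkowski, On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes, \emph{Geom. Funct. Anal.} 7 (1997).

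\bibitem[CL]{CL} M. Chapman and A. Lubotzky, Stability of homomorphisms, coverings and cocycles II: examples, applications and open problems, \emph{Adv. Math.} (2025).

\bibitem[DD]{DD} Y. Dikstein and I. Dinur, Coboundary and cosystolic expansion without dependence on dimension or degree, arXiv:2304.01608.

\bibitem[DM]{DM} I. Dinur and R. Meshulam, Near coverings and cosystolic expansion, \emph{Arch. Math.} 118 (2022).

\bibitem[DKW]{DKW} D. Dotterrer, T. Kaufman and U. Wagner, On expansion and topological overlap, \emph{Geom. Dedicata} 195 (2018).

\bibitem[EL]{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and finite sets}, North-Holland, 1975.

\bibitem[EK]{EK} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every dimension, \emph{J. Amer. Math. Soc.} 37 (2024).

\bibitem[FH]{FH} W. Feit and G. Higman, The nonexistence of certain generalized polygons, \emph{J. Algebra} 1 (1964).

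\bibitem[FL]{FL} M. Fr\k{a}czyk and B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, arXiv:2609.40200.

\bibitem[Gar]{Gar} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, \emph{Ann. of Math.} 97 (1973).

\bibitem[GO]{GO} Z. Grinbaum-Reizis and I. Oppenheim, Curvature criterion for vanishing of group cohomology, arXiv:1912.05839.

\bibitem[Gro]{Gro} M. Gromov, Singularities, expanders and topology of maps. Part 2: from combinatorics to topology via algebraic isoperimetry, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem[GW]{GW} A. Gundert and U. Wagner, On eigenvalues of random complexes, \emph{Israel J. Math.} 216 (2016).

\bibitem[Kas]{Kas} M. Kassabov, Subspace arrangements and property T, \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, \emph{Geom. Funct. Anal.} 26 (2016).

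\bibitem[KM]{KM} T. Kaufman and D. Mass, Improved small set expansion in high dimensional expanders, arXiv:2512.10385.

\bibitem[LMM]{LMM} A. Lubotzky, R. Meshulam and S. Mozes, Expansion of building-like complexes, \emph{Groups Geom. Dyn.} 10 (2016).

\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels and U. Vishne, Explicit constructions of Ramanujan complexes of type $\widetilde A_d$, \emph{European J. Combin.} 26 (2005).

\bibitem[OAI]{OAI} OpenAI, Bounded-degree coboundary expanders in every dimension, preprint, September 2026, github.com/openai/math.

\bibitem[Opp15]{Opp15} I. Oppenheim, Isoperimetric inequalities and topological overlapping for quotients of affine buildings, arXiv:1501.04940.

\bibitem[Opp18]{Opp18} I. Oppenheim, Local spectral expansion approach to high dimensional expanders part I: descent of spectral gaps, \emph{Discrete Comput. Geom.} 59 (2018).

\bibitem[Opp20]{Opp20} I. Oppenheim, Local spectral expansion approach to high dimensional expanders part II: mixing and geometrical overlapping, \emph{Discrete Comput. Geom.} 64 (2020).

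\bibitem[Opp24]{Opp24} I. Oppenheim, Property (T) for groups acting on affine buildings, preprint, 2024.

\bibitem[Par]{Par} J. Parkinson, Buildings and Hecke algebras, \emph{J. Algebra} 297 (2006).

\bibitem[Tit]{Tits} J. Tits, Immeubles de type affine, in \emph{Buildings and the geometry of diagrams}, Lecture Notes in Mathematics 1181, Springer, 1986.

\bibitem[VM]{VM} H. Van Maldeghem, \emph{Generalized polygons}, Birkh\"auser, 1998.

\bibitem[Wei]{Weiss} R. M. Weiss, \emph{The structure of affine buildings}, Annals of Mathematics Studies 168, Princeton University Press, 2009.

\bibitem[\.Zuk]{Zuk} A. \.Zuk, La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres, \emph{C. R. Acad. Sci. Paris} 323 (1996).

\end{thebibliography}

\end{document}
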